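\documentclass[a4paper,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}\newcommand{\kk}{\mathfrak k}\newcommand{\p}{\mathfrak p}
\newcommand{\cA}{\mathcal A}\newcommand{\cC}{\mathcal C}
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\PSL}{PSL}

\title{Totally elliptic representations into simple Lie groups}
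\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A representation of a surface group is totally elliptic when the image of each simple closed curve lies in a compact subgroup. Maret classified these representations for $\PSL_2\R$ and $\PSL_2\C$. For every non-compact simple Lie group and all but finitely many surfaces, we classify those that are Zariski dense and non-trivial at the punctures: the surface is a sphere, the group is Hermitian, and the representation is of Deroin--Tholozan type. Every Hermitian group occurs. We deduce that semisimple totally elliptic representations into $\GL_r\C$ are unitary in large genus.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}
Let $\Sigma$ be a connected oriented surface of genus $g$ with $n$ punctures, and let $\pi=\pi_1\Sigma$. A representation of $\pi$ into a Lie group is \emph{totally elliptic} if it sends each simple closed curve into a compact subgroup, and \emph{reduced} if no peripheral curve lies in its kernel. Maret proved that a reduced totally elliptic representation into $\PSL_2\R$ either has relatively compact image or is one of the punctured sphere representations of Deroin--Tholozan \cite[Theorem~A]{Maret}. He also treated $\PSL_2\C$. The purpose of this paper is to carry his classification over to all simple Lie groups.

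Throughout, $G$ is the group of real points of a connected adjoint real algebraic group whose Lie algebra $\g$ is simple. Every connected simple Lie group with trivial centre is the identity component of such a group. Zariski density is understood over $\R$. We write $K$ for a maximal compact subgroup, and call a non-compact $G$ \emph{Hermitian} if $G/K$ is a Hermitian symmetric space.

Suppose that $G$ is Hermitian, that $\rho\colon\pi\to G$ acts holomorphically on $G/K$, and that the positive loop $c_p$ around each puncture $p$ has elliptic image. Then $\rho(c_p)$ acts on the holomorphic tangent space at a fixed point with eigenvalues $e^{i\alpha_{p,j}}$, where $\alpha_{p,j}\in[0,2\pi)$. We put $|\alpha|=\sum_{p,j}\alpha_{p,j}$.

\begin{defn}\label{def:DT}
A Zariski dense representation $\rho\colon\pi\to G$ with elliptic peripheral images is a \emph{DT representation} if $g=0$, $G$ is Hermitian, and the following holds. For one of the two invariant complex structures on $G/K$ and some punctured Riemann sphere structure $X$ on $\Sigma$, there is a $\rho$-equivariant holomorphic map $f\colon\widetilde X\to G/K$ with
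\begin{equation}\label{eq:toledo}
-\int_X f^*c_1=\dim_\C(G/K)-\frac{|\alpha|}{2\pi},
\end{equation}
where $c_1$ is the first Chern form of $G/K$.
\end{defn}

The left-hand side of \eqref{eq:toledo} is a normalization of the Toledo number. For $\PSL_2\R$ one recovers the value $1-|\alpha|/2\pi$ and the representations of \cite{DT}.

\begin{thmx}\label{thm:A}
For every non-compact $G$ there is an integer $N(G)$ with the following property. If $g+n\geq N(G)$ and $\rho\colon\pi\to G$ is reduced, Zariski dense and totally elliptic, then $\Sigma$ is a punctured sphere, $G$ is Hermitian, and $\rho$ is a DT representation.
\end{thmx}

We prove a more precise statement. Call an element $x\in G$ \emph{non-hyperbolic} if all eigenvalues of $\Ad x$ have modulus one, and call a representation \emph{totally non-hyperbolic} if all simple closed curves have non-hyperbolic images. Given a Zariski dense $\rho$, let $M$ be the manifold of conjugacy classes of Zariski dense representations with the same peripheral conjugacy classes as $\rho$. The pure mapping class group acts on $M$, and \emph{orbit} always refers to this action. A subset of $M$ is \emph{bounded} if it has representatives in a compact subset of $\Hom(\pi,G)$.

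\begin{thmx}\label{thm:B}
Let $G$ be non-compact and $g+n\geq N(G)$. For a reduced Zariski dense representation $\rho\colon\pi\to G$ with elliptic peripheral images, the following are equivalent.
\begin{enumerate}
\item $\rho$ is totally non-hyperbolic.
\item The orbit of $[\rho]$ is bounded.
\item The connected component of $[\rho]$ in $M$ is bounded.
\item $\rho$ is a DT representation.
\end{enumerate}
When they hold, the holomorphic map of Definition~\ref{def:DT} exists for every $X$.
\end{thmx}

Theorem~\ref{thm:A} follows from the implication (1)$\Rightarrow$(4). The list of groups it allows cannot be shortened.

\begin{thmx}\label{thm:C}
If $G$ is Hermitian, $g=0$ and $n\geq3$, then reduced Zariski dense totally elliptic representations $\pi\to G$ exist.
\end{thmx}

The proof of Theorem~\ref{thm:B} has three steps. On a large surface, the images of simple closed curves escape any prescribed algebraic hypersurface (Section~\ref{sec:curves}). Applied to a representation together with its first-order deformations, this shows that Dehn twists move $[\rho]$ densely through its whole component (Section~\ref{sec:orbits}). The component then turns out to be bounded and the energy of harmonic maps is constant on it. This forces a variation of Hodge structure, which a degree count shows to be of Hermitian type (Section~\ref{sec:simple}).

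\subsection{Applications and generalizations}
In large genus, Zariski density can be replaced by semisimplicity.

\begin{thmx}\label{thm:D}
For every $r$ there is an integer $g(r)$ such that, if $g\geq g(r)$ and $n\geq0$, every semisimple totally elliptic representation $\pi\to\GL_r\C$ is conjugate into $\mathrm U(r)$.
\end{thmx}

The dynamical step holds for all $G$, including compact and complex groups, and for arbitrary peripheral classes.

\begin{thmx}\label{thm:E}
For every $G$ there is an integer $N_1(G)$ with the following property. Let $g+n\geq N_1(G)$ and let $\rho\colon\pi\to G$ be reduced and Zariski dense. If $\rho$ is totally non-hyperbolic or has bounded orbit, then $G$ has a compact maximal algebraic torus, and the closure of the orbit of $[\rho]$ in $M$ is a union of connected components.
\end{thmx}

Since $\dim M>0$ on large surfaces, for a given $G$ only finitely many surfaces carry a reduced Zariski dense representation with finite orbit.

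\subsection{Motivations and earlier work}
Bounded components for $\PSL_2\R$ were found by Benedetto--Goldman \cite{BG} and Deroin--Tholozan \cite{DT}. Tholozan--Toulisse \cite{TT} and Feng--Zhang \cite{FZ} constructed them for the classical Hermitian groups. The contribution of Theorem~\ref{thm:C} is therefore a uniform proof that includes the two exceptional groups. Maret observed that the known compact components all occur in genus zero and carry holomorphic maps for every complex structure \cite[Section~1.4]{Maret}. Theorem~\ref{thm:B} shows that this is forced on large surfaces.

The closest result in higher rank is due to Wu \cite{Wu}. He studies local systems of minimal energy, which by definition underlie a variation of Hodge structure satisfying a vanishing condition. For generic local monodromy, he shows that they are unitary in positive genus and have at most two Hodge steps on spheres with many punctures. Our final degree count is a version of this. The main work here is to derive the Hodge structure and the vanishing condition from total ellipticity.

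Bounded orbits in rank two were described in \cite{CL,BGMW}, and density theorems for $\mathrm{SU}(2)$ and for DT components appear in \cite{PX,BFM}. For finite orbits, Landesman--Litt \cite{LL} give an explicit genus bound in every rank, and Bronstein--Maret \cite{BM} bound the number of punctures in rank two. Cantat--Dupont--Martin-Baillon \cite{CDM} prove a counterpart of Theorem~\ref{thm:E} for automorphisms of free groups of large rank.

\subsection{Perspectives}
Exceptional surfaces cannot be avoided for general $G$. In $G=\mathrm{SO}(4,1)$, pick $a,b$ in a compact maximal torus with $a,b,ab$ regular, and perturb $(a,b)$ to a Zariski dense pair. This gives a totally elliptic representation of the $3$-punctured sphere into a non-Hermitian group. In large rank there are also the quantum examples of \cite{KS}, which exist in arbitrarily large genus. Semisimplicity is needed in Theorem~\ref{thm:D}, because Bass found an unbounded free subgroup of $\mathrm{SL}_3\C$ made of elliptic elements \cite{Bass}.

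We do not compute $N(G)$ or classify the representations of the exceptional surfaces. In particular, Maret's theorem remains the stronger one for $\PSL_2\R$ and small surfaces.

\section{Simple closed curves on large surfaces}\label{sec:curves}

\subsection{Overview}
We produce disjoint subsurfaces whose simple loops span a given matrix algebra. It follows that simple loops avoid hypersurfaces (Proposition~\ref{prop:density}). We then describe one hypersurface that will be used to find curves of infinite order.

\subsection{Rows of subsurfaces}
Remove an open disc from $\Sigma$ and place the base point $*$ on its boundary. Arcs ending at $*$ are then ordered from left to right. Loops are concatenated from left to right. A simple loop is \emph{positive} if it leaves $*$ to the left of where it returns.

A \emph{block} is a connected subsurface $B$ with one boundary circle, possibly punctured, together with an embedded arc from $*$ to $\partial B$, called its \emph{tether}. It defines a subgroup $\pi_B\subset\pi$. Let $S_B\subset\pi_B$ consist of $1$ and the positive simple loops in a thin neighbourhood of $B$ and its tether. The set $S_B$ generates $\pi_B$. A \emph{row} is a sequence of blocks that meet only at $*$, tethers included, listed from left to right.

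\begin{fact}\label{fact:rows}
Let $B_1,\dots,B_k$ be a row.
\begin{enumerate}
\item A product $x_1\cdots x_k$ with $x_i\in S_{B_i}$ is trivial or a positive simple loop. The blocks can be \emph{merged} into a block $B$ such that the $\pi_{B_i}$ generate $\pi_B$ and $S_B\supset S_{B_1}\cdots S_{B_k}$.
\item One can add a block $B_0$ on the left so that $\pi_{B_0},\dots,\pi_{B_k}$ generate $\pi$.
\item Let $x\in S_{B_0}$ and $j\leq k$. After discarding $B_0$, one can change the tethers so that $\pi_{B_i}$ becomes $x\pi_{B_i}x^{-1}$ for $i\leq j$ and is unchanged for $i>j$.
\item Changing the tether of $B_i$ moves it just to the right of $B_{i+1}$, at the cost of conjugating $\pi_{B_i}$ by an element of $\pi_{B_{i+1}}$.
\end{enumerate}
\end{fact}

For (1), smooth the corners between consecutive loops, and take a regular neighbourhood of the row. For (2), take the complement of that neighbourhood. For (3), run the first $j$ tethers in parallel along $x$. For (4), run the tether around $\partial B_{i+1}$.

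\begin{lem}\label{lem:span}
Let $\sigma\colon\pi\to\GL(V)$ be a finite-dimensional representation and $\cA\subset\End V$ a unital subalgebra of dimension $d$. Suppose given a row of $(2^ddk)^d$ blocks such that, for each of its blocks $B$, the $\sigma(\pi)$-conjugates of $\sigma(\pi_B)$ generate the algebra $\cA$. By discarding, re-tethering and merging blocks, one can obtain a row of $k$ blocks $B$ for each of which $\sigma(S_B)$ spans $\cA$.
\end{lem}

\begin{proof}
The \emph{algebra of a block} $B$ is the span of $\sigma(\pi_B)$. Put $m=2^ddk$ and cut the row into $m$ segments of equal length. If one segment generates a smaller algebra than the whole row, keep only that segment and repeat. This happens at most $d-1$ times. Merging each segment at the last stage gives a row of $m$ blocks with the same algebra $A$.

Suppose that $A\neq\cA$. Then $\sigma(\pi)$ does not normalize $A$, whereas the groups of our $m$ blocks do. By Fact~\ref{fact:rows}(2), there is $x\in S_{B_0}$ with $A'=\sigma(x)A\sigma(x)^{-1}\neq A$. Conjugate the first half of the row by $x$, and use Fact~\ref{fact:rows}(4) to interleave it with the second half. Each block that was moved has algebra $a^{-1}A'a$ for some invertible $a\in A$. Merging in pairs gives $m/2$ blocks, all with the algebra generated by $A$ and $A'$. This algebra is strictly larger than $A$. After fewer than $d$ such steps we have at least $dk$ blocks with algebra $\cA$.

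Let $B_1,\dots,B_d$ be consecutive blocks of this row, and let $W_j$ be the span of $\sigma(S_{B_1}\cdots S_{B_j})$. These spaces increase with $j$ and contain $1$. If $W_j=W_{j+1}$, then $W_j$ is stable under right multiplication by $\sigma(S_{B_{j+1}})$, hence by $\cA$, and so $W_j=\cA$. Therefore $W_d=\cA$, and it remains to merge the blocks in groups of $d$.
\end{proof}

The next lemma supplies an initial row in large genus. Its pigeonhole argument follows Dunfield--Thurston \cite{DuT}.

\begin{lem}\label{lem:handles}
Let $\sigma\colon\pi\to H$ be a homomorphism, and let $H_0\subset H$ be a normal subgroup of index at most $q$ with $\sigma(\pi)\cap H_0\neq1$. If $g\geq q(m+q)$, then there is a row of $m$ one-holed tori $B$ with $1\neq\sigma(\pi_B)\subset H_0$.
\end{lem}

\begin{proof}
Take a row of $q(m+q)$ one-holed tori and split it into groups of $q$. In each group choose non-separating positive simple loops $a_1,\dots,a_q$, one per torus. Two of the $q+1$ partial products agree modulo $H_0$, so some $b=a_{i+1}\cdots a_j$ has $\sigma(b)\in H_0$. This loop is simple and non-separating. We thus obtain a row of $m+q$ tori, each with standard generators $a,b$ such that $\sigma(b)\in H_0$.

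Let $B$ be one of them and $w$ a loop in its complement. Cut along $b$, drag one of the two holes along $w$, and reglue. Modulo the normal closure of $b$, this homeomorphism replaces $a$ by $wa$ and fixes the loops in the complement of $B$. We apply such homeomorphisms to the row. Whenever two tori have the same non-trivial value of $\sigma(a)$ modulo $H_0$, we can make one of these values trivial without changing the others. Eventually at least $m$ tori have image in $H_0$.

If one of these has trivial image, then its complement has image $\sigma(\pi)$. Dragging along a loop $w$ with $1\neq\sigma(w)\in H_0$ makes its image non-trivial. Since $\sigma(b)=1$, the images of the other tori do not change.
\end{proof}

\subsection{Escaping hypersurfaces}

\begin{prop}\label{prop:density}
Let $H=G\ltimes\g^s$ with $s\geq0$, and let $P$ be a non-zero polynomial function on $H^k$. There is an integer $N$, depending only on $H$ and $P$, with the following property. If $g+n\geq N$ and $\sigma\colon\pi\to H$ is Zariski dense with reduced projection to $G$, then there are a row $B_1,\dots,B_k$ and loops $x_i\in S_{B_i}$ with $P(\sigma(x_1),\dots,\sigma(x_k))\neq0$.
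\end{prop}

\begin{proof}
Polynomial functions on $H$ are matrix coefficients. So there is an algebraic representation $V$ of $H$ such that $P$ extends to a multilinear form on $\cA^k$, where $\cA\subset\End V$ is the span of $H$.

If $h\in\sigma(\pi)$ has non-trivial image in $G$, then its $\sigma(\pi)$-conjugates generate a Zariski dense subgroup of $H$. Indeed, the Zariski closure of that subgroup is normal in $H$, so its Lie algebra is an ideal. This ideal maps onto $\g$, and hence also contains $[\g,\g^s]=\g^s$.

By Lemma~\ref{lem:span}, it now suffices to find a long row of blocks with non-trivial images in $G$. If $n$ is large, take once-punctured discs. If $g$ is large, apply Lemma~\ref{lem:handles} with $q=1$ to the projection of $\sigma$ to $G$.
\end{proof}

We will use the following theorem of Laurent \cite{Laurent}: the torsion points on a proper subvariety of a complex algebraic torus lie in finitely many proper algebraic subgroups. Relations between roots of unity play a similar role in the rank two classification of finite orbits \cite{LT}.

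\begin{lem}\label{lem:torsion}
Let $J=(\dim G)^2+1$. There is a non-zero polynomial $P_{\rm tor}$ on $G^{2J}$ that vanishes at $(x_1,\dots,x_J,y_1,\dots,y_J)$ whenever all the products $x_iy_j$ have finite order.
\end{lem}

\begin{proof}
We may work in the complexification of $G$. Let $T$ be a maximal torus. The matrix $(\tr\Ad(x_iy_j))_{i,j}$ has rank at most $(\dim G)^2<J$. So if each $x_iy_j$ is conjugate to $t_{ij}\in T$, then $(t_{ij})$ lies on the proper subvariety $\det(\tr\Ad t_{ij})=0$ of $T^{J^2}$. By Laurent's theorem, its torsion points satisfy one of finitely many relations $\prod\chi_{ij}(t_{ij})=1$, where the characters $\chi_{ij}$ are not all trivial.

The tuples $(x,y)$ that satisfy a given relation for some choice of the $t_{ij}$ form a constructible set. We claim that it is not Zariski dense. Otherwise it contains an open set on which all the $x_iy_j$ are regular semisimple. Locally there are finitely many holomorphic choices of the $t_{ij}$, so one choice satisfies the relation identically. Writing $f_{ij}=\log\chi_{ij}(t_{ij})$, we find that $\sum f_{ij}(x_iy_j)$ is constant on an open set.

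Replace one $x_i$ by $e^{sY}x_i$ and one $y_j$ by $y_je^{tY'}$, and take the mixed derivative. Only one term survives, which gives $\partial_s\partial_tf_{ij}(e^{sY}ze^{tY'})=0$ for all $Y,Y'$ and all $z$ in an open set. Thus $df_{ij}$ is a closed left-invariant $1$-form. It vanishes because $\g=[\g,\g]$. Hence every $\chi_{ij}$ is trivial, a contradiction.
\end{proof}

\section{Mapping class group orbits}\label{sec:orbits}

\subsection{Overview}
This section proves Theorem~\ref{thm:E}. As in \cite{PX}, powers of a Dehn twist approximate a continuous twist. Proposition~\ref{prop:density} guarantees that there are enough of these twists.

\subsection{The manifold $M$}
We recall some standard facts. For tuples in $G$, generating a Zariski dense subgroup is a Zariski open condition, and some pairs satisfy it \cite{AB}. The group $G$ acts freely and properly on Zariski dense representations. If $C_p$ are the peripheral classes, then $M$ is a real analytic manifold of dimension $(2g-2)\dim G+\sum_p\dim C_p$. For reduced representations this tends to infinity with $g+n$.

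The tangent space $T_\rho M$ is the image of $H^1_c(\Sigma,\g)$ in $H^1(\pi,\g)$. Poincar\'e duality and the Killing form $\kappa$ give it a symplectic form $\omega$ \cite{GHJW}.

A subset of $M$ is bounded if and only if each function $\tr\Ad\rho(w)$, $w\in\pi$, is bounded on it \cite{RS}. It suffices to check this on the words of length at most $L=2^{\dim G}$ in any finite symmetric generating set \cite{Procesi}.

\begin{lem}\label{lem:cocycles}
Let $\rho$ be Zariski dense. Let $u_1,\dots,u_s$ be cocycles whose classes in $H^1(\pi,\g)$ are independent over the field $\End_G(\g)$, which is $\R$ or $\C$. Then $(\rho,u_1,\dots,u_s)\colon\pi\to G\ltimes\g^s$ is Zariski dense. In particular, no non-zero tangent vector to $M$ annihilates all the functions $\tr\Ad\rho(w)$.
\end{lem}

\begin{proof}
The Zariski closure meets $\g^s$ in a $G$-submodule. If this submodule is proper, it is killed by a non-zero map $(\xi_i)\mapsto\sum\lambda_i\xi_i$ with $\lambda_i\in\End_G(\g)$. Then $\sum\lambda_iu_i$ comes from an algebraic cocycle on $G$, which is a coboundary because $G$ is semisimple. This contradicts independence. For the last assertion take $s=1$, and note that $\tr(\ad\xi\,\Ad x)$ is a non-zero polynomial on $G\ltimes\g$.
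\end{proof}

\subsection{Good curves}
A regular semisimple element $x\in G$ lies in a unique maximal algebraic torus. Let $T_x$ be its group of real points. There are finitely many conjugacy classes of such tori. In a non-compact one, the non-hyperbolic elements form an algebraic subgroup of smaller dimension. Consequently there is a non-empty, conjugation-invariant, Zariski open set of regular semisimple elements $x$ with the property that \emph{if $x$ is non-hyperbolic, then $T_x$ is compact}. We call its elements \emph{generic}.

Let $\gamma\in\pi$ represent a simple closed curve, with $x=\rho(\gamma)$ generic, and let $\mathfrak t$ be the Lie algebra of $T_x$. Projecting $u(\gamma)$ orthogonally to $\mathfrak t$ defines a linear map $p_\gamma\colon T_\rho M\to\mathfrak t$. We say that $\gamma$ is \emph{good} for $\rho$ if $p_\gamma$ is surjective.

For $t\in T_x$, cutting the flat bundle along $\gamma$ and regluing it by $t$ gives a representation $t\cdot\rho$ with the same peripheral classes. The value $t=x$ corresponds to a Dehn twist. Let $\tau_\gamma\colon\mathfrak t\to T_\rho M$ be the derivative at $t=1$. The class $\tau_\gamma Y$ is Poincar\'e dual to the cycle $\gamma\otimes Y$ \cite{Goldman}, so
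\begin{equation}\label{eq:goldman}
\omega(\tau_\gamma Y,v)=\pm\kappa(Y,p_\gamma v).
\end{equation}
In particular, $\tau_\gamma$ is injective when $\gamma$ is good.

\begin{lem}\label{lem:good}
There is an integer $N_1(G)$ such that the following holds whenever $g+n\geq N_1(G)$ and $\rho$ is reduced and Zariski dense.
\begin{enumerate}
\item Some good curve has image of infinite order.
\item If $\g_\C$ is simple and $u,v\in T_\rho M$ are non-zero, then $\kappa(p_\gamma u,p_\gamma v)\neq0$ for some good curve $\gamma$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $e=\dim\mathfrak t$ and $s=e+1$. When $g+n$ is large, we can choose $u_1,\dots,u_s\in T_\rho M$ as in Lemma~\ref{lem:cocycles}. Put $\sigma=(\rho,u_1,\dots,u_s)$.

Let $q_x(z)=\det(z-\Ad x)/(z-1)^e$ and $Q_x=q_x(\Ad x)$. Then $Q_x$ is polynomial in $x$. For regular semisimple $x$ it is a non-zero multiple of the projection to $\mathfrak t$. Multiply a non-zero polynomial that vanishes at all non-generic $x$ by the sum of the squared $e\times e$ minors of $(Q_x\xi_1,\dots,Q_x\xi_e)$. This gives a non-zero polynomial $P_1$ on $G\ltimes\g^s$, and every simple closed curve $\gamma$ with $P_1(\sigma(\gamma))\neq0$ is good.

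For (1), apply Proposition~\ref{prop:density} with $k=2J$ to $P_{\rm tor}\cdot\prod_{i,j}P_1(x_iy_j)$. The resulting curves $x_iy_j$ are simple by Fact~\ref{fact:rows}(1). They are good, and not all of them have image of finite order.

For (2), we have $\End_G(\g)=\R$. After rescaling $v$, we may arrange that $u=u_1$ and $v=u_j$ with $j\in\{1,2\}$. Apply Proposition~\ref{prop:density} with $k=1$ to $P_1\cdot\kappa(Q_x\xi_1,Q_x\xi_j)$. All three polynomials used are non-zero and depend only on $G$.
\end{proof}

\begin{lem}\label{lem:bounded-good}
If the orbit of $[\rho]\in M$ is bounded, then every good curve has non-hyperbolic image.
\end{lem}

\begin{proof}
Let $x=\rho(\gamma)$, and let $e^Y$, with $Y\in\mathfrak t$, be its hyperbolic part. For $w\in\pi$, the function $t\mapsto\tr\Ad(t\cdot\rho)(w)$ is a linear combination $\sum c_\chi\chi(t)$ of algebraic characters. By assumption, $\sum c_\chi\chi(x)^k$ is bounded for $k\in\Z$. Hence $\sum_{\chi(x)=\lambda}c_\chi=0$ whenever $|\lambda|\neq1$. The value at $t=e^{sY}$ is $\sum c_\chi|\chi(x)|^s$, which is therefore independent of $s$. Lemma~\ref{lem:cocycles} gives $\tau_\gamma Y=0$, so $Y=0$.
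\end{proof}

\subsection{Orbit closures}

\begin{proof}[Proof of Theorem~\ref{thm:E}]
Let $F\subset M$ be the orbit closure. Every point of $F$ satisfies the hypothesis made on $\rho$. So at every point of $F$, all good curves have non-hyperbolic image (using Lemma~\ref{lem:bounded-good} in the bounded case), and their tori are compact. Good curves exist by Lemma~\ref{lem:good}(1). Thus $G$ has a compact maximal algebraic torus. In particular $\g$ is not complex, so $\g_\C$ is simple.

Let $\gamma$ be good at $y\in F$, with torus $T$. For $z$ near $y$, choose representatives $\rho_z$, depending analytically on $z$, such that $\lambda(z)=\rho_z(\gamma)$ lies in $T$. The map $\lambda$ is a submersion with derivative $p_\gamma$. The twist $t\cdot z\in M$ is defined and analytic for $(t,z)$ near $(1,y)$. Since $F$ is closed and invariant under Dehn twists,
\begin{equation}\label{eq:twist}
z\in F\ \text{ and }\ t\in\overline{\langle\lambda(z)\rangle}\quad\Longrightarrow\quad t\cdot z\in F .
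\end{equation}

\emph{The set $F$ has interior points.} Let $O\subset F$ be an analytic submanifold of $M$ of the largest possible dimension. By Lemma~\ref{lem:good}(1) and \eqref{eq:twist}, $\dim O\geq1$. Let $y\in O$, let $\gamma$ be good at $y$, and let $O'$ be a small connected neighbourhood of $y$ in $O$. Denote by $T'\subset T$ the closed subgroup generated by $\lambda(O')$.

If a character $\chi$ of $T$ is non-trivial on $T'$, then $\{\chi\circ\lambda=1\}$ is a proper analytic subset of $O'$. By Baire's theorem, $\overline{\langle\lambda(z)\rangle}=T'$ for a dense set of $z\in O'$. So the twist map sends a neighbourhood of $(1,y)$ in $T'\times O'$ into $F$. By maximality of $\dim O$, its derivative at $(1,y)$ has image $T_yO$. Since $p_\gamma(T_yO)$ lies in the Lie algebra of $T'$, we get
\[
\tau_\gamma p_\gamma(T_yO)\subset T_yO .
\]
Suppose that $T_yO\neq T_yM$. Pick a non-zero $u\in T_yO$ and a non-zero $v$ that is $\omega$-orthogonal to $T_yO$. Then \eqref{eq:goldman} gives $\kappa(p_\gamma u,p_\gamma v)=0$ for all good $\gamma$, contrary to Lemma~\ref{lem:good}(2). Hence $O$ is open.

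\emph{The set $F$ is open.} Let $F'$ be the closure of the interior of $F$. Let $y\in F'$ and let $\gamma$ be good at $y$. Since $\lambda$ is a submersion, the points $z$ with $\overline{\langle\lambda(z)\rangle}=T$ are dense near $y$. By \eqref{eq:twist} and continuity, small twists send interior points of $F$ near $y$ into $F$. Being local diffeomorphisms, they send them to interior points. They therefore preserve $F'$ near $y$.

By \eqref{eq:goldman} and Lemma~\ref{lem:good}(2), no non-zero vector is $\omega$-orthogonal to the images of all the $\tau_\gamma$ with $\gamma$ good. So finitely many of these images span $T_yM$. Composing the corresponding small twists shows that $F'$ contains a neighbourhood of $y$. Thus $F'$ is non-empty, open, closed and invariant. It meets the orbit of $[\rho]$, hence contains it, and $F=F'$.
\end{proof}

\section{Totally elliptic representations into simple Lie groups}\label{sec:simple}

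\subsection{Overview}
After recalling some non-abelian Hodge theory, we show that totally non-hyperbolic components are bounded and consist of variations of Hodge structure. We then treat positive genus and genus zero, and prove Theorems~\ref{thm:B} and~\ref{thm:C}. Until Section~\ref{sec:end}, we assume that $G$ is non-compact, $\g_\C$ is simple, $\chi(\Sigma)<0$, and the peripheral classes are elliptic.

\subsection{Harmonic maps}
Let $X$ be a punctured Riemann surface structure on $\Sigma$. A $\rho$-equivariant map $f\colon\widetilde X\to G/K$ splits the flat adjoint bundle as $\kk\oplus\p$. The flat connection becomes $\nabla=D+\psi$, where $D$ is a metric connection preserving the splitting and $\psi$ is the $\p$-valued $1$-form corresponding to $df$. We write $\psi=\theta+\bar\theta$ with $\theta$ of type $(1,0)$. Let $E(\rho,X)$ be the infimum of the energy $\int_X|\psi|^2$ over all such $f$.

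\begin{thm}\label{thm:NAH}
Let $[\rho]\in M$.
\begin{enumerate}
\item \cite{Corlette,Simpson} There is a unique equivariant harmonic map of finite energy, and it minimizes the energy. In a coordinate $z$ at a puncture, $|\psi|=O(|z|^{\varepsilon-1})$ for some $\varepsilon>0$. Extended by its bounded sections, $(\g_\C,D^{0,1},\ad\theta)$ is a stable parabolic Higgs bundle of parabolic degree zero. Its weights at $p$ are the numbers $a\in[0,1)$ such that $e^{2\pi ia}$ is an eigenvalue of $\Ad\rho(c_p)$. Parabolic degrees are given by Chern--Weil integrals.
\item \cite{Simpson}, \cite[Chapter~10]{Mochizuki} There is a continuous path $[\rho_t]\in M$, $t>0$, with $\rho_1=\rho$, whose Higgs bundles are obtained by multiplying $\theta$ by $t$.
\item \cite{Konno,BB} The unit circle acts smoothly on $M$ by $\nabla\mapsto D+t\theta+\bar t\bar\theta$. The space $T_\rho M$ is identified with the space of $L^2$ harmonic $\g$-valued $1$-forms, whose $\kk$- and $\p$-parts are the variations of $D$ and $\psi$.
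\item \cite[Section~2]{Simpson} If $\ad\theta$ is nilpotent, then the harmonic map is Lipschitz for the hyperbolic metric of $X$, with a constant that depends only on $G$.
\end{enumerate}
\end{thm}

Most of these references work with vector bundles, and we apply them to $\g_\C$. The correspondence respects tensor operations, so the bracket and the Cartan involution are carried along and the deformations stay in $G$. See \cite{BGM} for an intrinsic treatment of real groups. The deformations are irreducible on $\g_\C$ by stability, and have infinite image because $\theta\neq0$. They are therefore Zariski dense.

\begin{lem}\label{lem:usc}
On the closed set of all representations with given elliptic peripheral classes, $E(\cdot,X)$ is finite and upper semicontinuous. In particular, it is bounded on bounded subsets of $M$.
\end{lem}

\begin{proof}
For finiteness, choose an equivariant map that is locally constant near the punctures. If $\rho_j\to\rho$, then $\rho_j(c_p)$ is conjugate to $\rho(c_p)$ by elements tending to $1$. So the $\rho_j$ are holonomies of flat connections that converge smoothly to $\nabla$ and agree with it outside a fixed compact set. The energy of a fixed section of the $G/K$-bundle converges along this sequence. Taking the infimum over sections gives semicontinuity.
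\end{proof}

\subsection{Bounded components}
Schwarz lemmas are used to control simple closed curves in \cite{DT,TT}, and the link between constant energy and bounded orbits appears in \cite{LamLitt}.

\begin{lem}\label{lem:nilpotent}
Let $\cC$ be a component of $M$ and $X$ any complex structure. Then $\cC$ is bounded if and only if $\ad\theta$ is nilpotent at all its points. In this case, for every $[\rho]\in\cC$:
\begin{enumerate}
\item $|\tr\Ad\rho(w)|$ is bounded in terms of $G$, $\Sigma$ and $w\in\pi$ alone, independently of the peripheral classes;
\item $\rho$ is totally non-hyperbolic and has bounded orbit;
\item $E(\rho,X)$ does not depend on $X$.
\end{enumerate}
\end{lem}

\begin{proof}
In any metric, the norm of an endomorphism dominates its eigenvalues. So if $\ad\theta$ is not nilpotent, then $E(\rho_t,X)\geq ct^2$ for some $c>0$, and $\cC$ is unbounded by Lemma~\ref{lem:usc}. If $\ad\theta$ is nilpotent, then Theorem~\ref{thm:NAH}(4) bounds the translation length of $\rho(w)$ by a constant times the hyperbolic length of $w$ in $X$. This proves the equivalence and (1).

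Mapping classes permute the bounded components, so (1) shows that orbits are bounded. The estimate on translation lengths now holds for every $X$, and any simple closed curve can be made arbitrarily short. This gives (2).

Nilpotency implies $\kappa(\theta,\theta)=0$, so the harmonic map is weakly conformal for every $X$. Composing it with a Teichm\"uller map gives $E(\rho,X')\leq\cosh(2\delta)E(\rho,X)$, where $\delta$ is the Teichm\"uller distance from $X$ to $X'$. Divide the geodesic between them into $k$ equal parts. Since $\cosh(2\delta/k)^k\to1$, we get $E(\rho,X')\leq E(\rho,X)$, and (3) follows by symmetry.
\end{proof}

\begin{prop}\label{prop:bounded}
If $g+n$ is large enough in terms of $G$, then every component $\cC$ of $M$ that consists of reduced totally non-hyperbolic representations is bounded.
\end{prop}

\begin{proof}
Let $\widetilde\cC$ be a connected component of the preimage of $\cC$ in $\Hom(\pi,G)$. It is an analytic manifold that maps onto $\cC$. A generic tuple of $(\dim G)^2$ elements of $G$ generates a Zariski dense subgroup and, by Burnside's theorem, spans $\End\g$. Apply Proposition~\ref{prop:density} to one point of $\widetilde\cC$ and merge the blocks in groups of $(\dim G)^2$. We obtain a row $B_1,\dots,B_{L+1}$ such that, for every $i$,
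\[
\rho(\pi_{B_i})\text{ is Zariski dense}\quad\text{and}\quad\Ad\rho(S_{B_i})\text{ spans }\End\g .
\]
By analyticity, this holds for $\rho$ in a dense open subset of $\widetilde\cC$. On that subset, $\rho\mapsto\rho(\partial B_i)$ is a submersion to $G$, because the restrictions of $\rho$ to both sides of $\partial B_i$ have trivial centralizer. So on a smaller dense open subset $U$, all the $\rho(\partial B_i)$ are regular semisimple, and hence elliptic. Complete the row by a block $B_0$.

Fix $\rho\in U$ and $i\geq1$, and view $\Sigma_i=\Sigma\setminus B_i$ as a punctured surface. Its fundamental group is generated by the $S_{B_j}$ with $j\neq i$. The restriction $\rho|_{\Sigma_i}$ is Zariski dense with elliptic peripheral images. We claim that its component $\cC_i$ is bounded.

Any point of $\cC_i$ is the endpoint of a path $\sigma_t$ starting at $\rho|_{\Sigma_i}$. After conjugating, we may assume that $\sigma_t(\partial B_i)$ is constant. Gluing $\sigma_t$ to $\rho|_{B_i}$ gives a path in $\cC$. For $x\in S_{B_j}$ with $j\neq i$ and $y\in S_{B_i}$, one of $xy$ and $yx$ is simple or trivial. Therefore
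\[
\bigl|\tr\bigl(\Ad\sigma_1(x)\Ad\rho(y)\bigr)\bigr|\leq\dim G .
\]
The fixed elements $\Ad\rho(y)$ span $\End\g$. So $\sigma_1(x)$ stays in a compact set that does not depend on the path, which proves the claim.

Now apply Lemma~\ref{lem:nilpotent}(1) to $\Sigma_i$. For $w\in\pi_1\Sigma_i$, it bounds $\tr\Ad\rho(w)$ independently of $\rho\in U$, and hence on all of $\cC$. Choose generators of $\pi$ in $\bigcup_jS_{B_j}$. A word of length at most $L$ omits one of $B_1,\dots,B_{L+1}$, so its trace is bounded on $\cC$. Thus $\cC$ is bounded.
\end{proof}

\subsection{Hodge gradings}
A \emph{Hodge grading} of $(\rho,X)$ is a $D$-parallel section $Z$ of $\kk$, for the harmonic map, with the following property. If $\g^k$ denotes the eigenbundle of $\ad Z$ for the eigenvalue $-ik$, then
\[
\kk_\C=\bigoplus_{k\text{ even}}\g^k,\qquad \p_\C=\bigoplus_{k\text{ odd}}\g^k,\qquad \theta\in\Omega^{1,0}(\g^{-1}).
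\]
The $\g^k$ are then the Hodge bundles of a polarized real variation of Hodge structure of weight zero.

\begin{prop}\label{prop:grading}
Let $g+n\geq N_1(G)$ and let $\cC$ be a bounded component of reduced representations. Then $(\rho,X)$ has a Hodge grading for every $[\rho]\in\cC$ and every $X$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:nilpotent}(3), the energy is constant along the orbit of any $y\in\cC$. By Theorem~\ref{thm:E}, the closure of this orbit contains every $y'\in\cC$. Lemma~\ref{lem:usc} gives $E(y')\geq E(y)$. So $E$ is constant on $\cC$.

Let $a$ be a closed compactly supported $\g$-valued $1$-form. Its class is tangent to $M$. Hence $a$ is the derivative of a path of flat connections $\nabla_s$ that have holonomy in $\cC$ and equal $\nabla$ outside a compact set. Using the harmonic map of $\rho$ as a competitor, we get
\[
E(\rho)=E(\nabla_s)\leq E(\rho)+2s\int_X\kappa(a\wedge *\psi)+O(s^2)
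\]
for both signs of $s$. So the integral vanishes for all $a$. The form $*\psi$ is $\nabla$-closed by harmonicity, and Poincar\'e duality shows that $*\psi=\nabla Z$ for some section $Z$. By the estimate in Theorem~\ref{thm:NAH}(1), both $f$ and $Z$ have a limit at each puncture in a flat trivialization. In particular, $|Z|$ is bounded.

Write $Z=Z_\kk+Z_\p$. Then
\[
DZ_\kk+[\psi,Z_\p]=0,\qquad DZ_\p+[\psi,Z_\kk]=*\psi .
\]
Take the divergence of the second equation, and use the first together with $D\psi=D{*\psi}=0$. With $\psi_1,\psi_2$ the components of $\psi$ in an orthonormal frame, this gives $\tr D^2Z_\p=\sum_j[\psi_j,[\psi_j,Z_\p]]$. Hence
\[
\tfrac12\Delta|Z_\p|^2=|DZ_\p|^2+|[\psi,Z_\p]|^2 .
\]
A bounded subharmonic function on $X$ is constant, so $Z_\p$ is flat. It vanishes because $\rho$ is Zariski dense. Thus $Z$ is a $D$-parallel section of $\kk$ with $[\psi,Z]=*\psi$, that is, $[Z,\theta]=i\theta$.

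The non-zero subbundle $\bigoplus_{k\in\Z}\g^k$ is preserved by $D$, $\theta$ and $\bar\theta$, so it is all of $\g_\C$. Finally, the product of $\exp(\pi\ad Z)$ and the Cartan involution commutes with $D$ and $\ad\psi$. It is a flat Lie algebra automorphism, hence the identity by irreducibility. This gives the parity condition.
\end{proof}

Given a Hodge grading, let $m_k=m_{-k}$ be the rank of $\g^k$. Let $d_k$ be the degree of its extension by bounded sections, and $\nu_k$ the number of its non-zero weights, counted with multiplicity over all punctures.

\begin{lem}\label{lem:hodge}
If $(\rho,X)$ has a Hodge grading, then $[\rho]$ is fixed by the circle, and $T_\rho M\otimes\C=\bigoplus_kH^{k,1-k}$ with
\begin{equation}\label{eq:hodge}
\dim H^{k,1-k}=d_{k-1}-d_k+(g-1)(m_k+m_{k-1})+\nu_{k-1}.
\end{equation}
The circle acts trivially on the component of $[\rho]$ if and only if $H^{k,1-k}=0$ for all $k<0$.
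\end{lem}

\begin{proof}
We use Zucker's theorem \cite{Zucker}; see \cite{DS,SS} for local monodromy of infinite order. It says that $L^2$ harmonic forms split according to total Hodge type, which gives $T_\rho M$ a real Hodge structure of weight one. Moreover, the $k$-th graded piece of the $L^2$ cohomology is the hypercohomology, on the compactification of $X$, of the complex
\[
\ad\theta\colon\g^k\longrightarrow\g^{k-1}_{>0}\otimes\Omega^1(\log).
\]
Here $\g^{k-1}_{>0}$ is the sheaf of sections whose norm tends to zero at the punctures. The $L^2$ cohomology vanishes in degrees $0$ and $2$. The second term of the complex has degree $d_{k-1}+\nu_{k-1}+(2g-2)m_{k-1}$. So Riemann--Roch gives \eqref{eq:hodge}.

For $|t|=1$, the gauge transformation that acts by $t^k$ on $\g^k$ preserves $D$ and takes $t\theta$ to $\theta$. Hence $[\rho]$ is fixed. By Theorem~\ref{thm:NAH}(3), the induced action on harmonic forms multiplies the $\g^k$-valued part by $t^k$ when $k$ is even. When $k$ is odd, it multiplies the $(1,0)$-part by $t^{k+1}$ and the $(0,1)$-part by $t^{k-1}$.

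A form in $H^{k,1-k}$ has its $(1,0)$-part in $\g^{k-1}$ and its $(0,1)$-part in $\g^k$. It is therefore multiplied by $t^{2\lfloor k/2\rfloor}$. So the action on $T_\rho M$ is trivial exactly when only $k=0,1$ occur. By complex conjugation it is enough to check $k<0$. Finally, a circle action on a connected manifold is trivial if and only if it is trivial on the tangent space at a fixed point.
\end{proof}

For the next two propositions, let $\cC$ be as in Proposition~\ref{prop:grading}, and fix $[\rho]\in\cC$ and $X$. Every point of $\cC$ is fixed by the circle, so the right-hand side of \eqref{eq:hodge} vanishes for all $k<0$. Let $\ell\geq1$ be the largest integer with $\g^{-\ell}\neq0$. A gap in the grading would give a flat subbundle, so $\ell\leq\dim G$.

\subsection{Positive genus}

\begin{prop}\label{prop:genus}
The genus of $\Sigma$ is zero, and $d_{-\ell}=-m_\ell$.
\end{prop}

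\begin{proof}
The subbundle $\g^{-\ell}$ is killed by $\ad\theta$, so its parabolic degree is negative by stability. The weights are non-negative, so $d_{-\ell}<0$. Taking $k=-\ell$ in \eqref{eq:hodge} gives $d_{-\ell}=(g-1)m_\ell$.
\end{proof}

\subsection{Genus zero}

\begin{prop}\label{prop:hermitian}
If $n\geq(\dim G)^2$, then $\ell=1$ and $\rho$ is a DT representation, with respect to the given $X$.
\end{prop}

\begin{proof}
For $1\leq k\leq\ell$, equation \eqref{eq:hodge} gives $d_{-k}=d_{-k-1}-m_k-m_{k+1}+\nu_{-k-1}$. Summing from $k$ to $\ell$, we get
\[
d_{-k}\geq-\dim G+\sum_{j>k}\nu_{-j}.
\]
Let $\mathfrak n=\bigoplus_{k\geq1}\g^{-k}$. Let $w$ be the sum of all its weights, and put $\nu=\sum_{j\geq2}\nu_{-j}$. The bundle $\mathfrak n$ is invariant under $\ad\theta$, so $\sum_{k\geq1}d_{-k}+w<0$ by stability. Hence
\begin{equation}\label{eq:budget}
\nu+w<\ell\dim G\leq(\dim G)^2 .
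\end{equation}

Suppose that $\ell\geq2$. We show that each puncture $p$ contributes at least $1$ to $\nu+w$, which contradicts \eqref{eq:budget}. The limit of $Z$ at $p$ defines a grading of the Lie algebra $\g_\C$, for which we keep the same notation. This grading is preserved by $c=\Ad\rho(c_p)$. The $D$-holonomy around small circles tends to the $\nabla$-holonomy, so the weights of $\g^k$ at $p$ are given by the eigenvalues of $c$ on $\g^k$.

Assume that $p$ contributes nothing to $\nu$. Then $c$ is the identity in degrees at most $-2$. The algebra $\mathfrak n$ and its complex conjugate generate a non-zero ideal, hence all of $\g_\C$. As $\rho$ is reduced, $c$ must have an eigenvector $v\in\g^{-1}$ with eigenvalue $\zeta\neq1$.

The algebra $\mathfrak n$ is the nilradical of a parabolic subalgebra. Its invariants in the irreducible module $\g_\C$ form an irreducible $\g^0$-module, so they equal $\g^{-\ell}$. Since $\ell\geq2$, there is an eigenvector $v'\in\mathfrak n$ of $c$ with $[v,v']\neq0$. This bracket lies in degrees at most $-2$, so $v'$ has eigenvalue $\zeta^{-1}$. The vectors $v$ and $v'$ are independent, and their weights add up to $1$. Thus $p$ contributes at least $1$ to $w$, as claimed.

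Therefore $\ell=1$. Then $Z$ is central in $\kk$ and $\ad Z$ is a complex structure on $\p$. So $G$ is Hermitian, and $f$ is holomorphic for this complex structure, with $f^*T^{1,0}(G/K)=\g^{-1}$. The parabolic degree of this bundle is $\int_Xf^*c_1=d_{-1}+|\alpha|/2\pi$. By Proposition~\ref{prop:genus}, $d_{-1}=-\dim_\C(G/K)$, which gives \eqref{eq:toledo}.
\end{proof}

\subsection{The classification}\label{sec:end}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Choose $N(G)\geq\max\{N_1(G),(\dim G)^2\}$ large enough for Proposition~\ref{prop:bounded}, whenever that proposition applies to $G$. Let $\cC$ be the component of $[\rho]$.

If $\g$ is complex, none of the four conditions holds. For (1) and (2) this follows from Theorem~\ref{thm:E}, and for (4) it is clear. For (3), the preimage of $\cC$ in $\Hom(\pi,G)$ is a connected complex algebraic variety, on which bounded regular functions are constant. If $\cC$ were bounded, all traces would be constant on it, contrary to Lemma~\ref{lem:cocycles}. So we may assume that $\g_\C$ is simple.

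Under (1) or (2), the orbit closure contains $\cC$ by Theorem~\ref{thm:E}. Under (2), this shows that $\cC$ is bounded. Under (1), it shows that $\cC$ consists of totally non-hyperbolic representations, so $\cC$ is bounded by Proposition~\ref{prop:bounded}.

Conversely, (3) implies (1) and (2) by Lemma~\ref{lem:nilpotent}. It implies (4), for every $X$, by Propositions~\ref{prop:genus} and~\ref{prop:hermitian}.

Finally, assume (4). The holomorphic map has finite energy by the Schwarz lemma, so it is the harmonic map. The complex structure of $G/K$ gives a Hodge grading with $\ell=1$. Equation \eqref{eq:toledo} says that $d_{-1}=-m_1$, so $H^{k,1-k}=0$ for $k<0$ by \eqref{eq:hodge}. By Lemma~\ref{lem:hodge}, the circle acts trivially on $\cC$. At each point of $\cC$, the eigenvalues of $\ad\theta$ are then invariant under all rotations, so they vanish. Lemma~\ref{lem:nilpotent} gives (3).
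\end{proof}

\subsection{Existence}
For $\PSL_2\R$, DT components shrink to an abelian representation as $|\alpha|\to2\pi$ \cite{DT}. We reverse this degeneration in an arbitrary Hermitian group.

\begin{proof}[Proof of Theorem~\ref{thm:C}]
We work in the identity component of $G$. Write $\g=\kk\oplus\p$, where $\p$ is a complex vector space with an invariant Hermitian product, antilinear in the first variable. Let $R$ be the central element of $K$ that acts on $\p$ by $\zeta=e^{2\pi i/n}$. Elements close to $R$ have a unique fixed point in $G/K$, which depends continuously on the element. Present $\pi$ by peripheral generators with $c_1\cdots c_n=1$, and put $\rho_0(c_j)=R$ for all $j$. Let $S$ be the set of representations with $\rho(c_1)\in K$.

We claim that $\rho_0$ is isolated among the $\rho\in S$ for which every $\Ad\rho(c_j)$ has the same eigenvalues as $\Ad R$. Such a representation close to $\rho_0$ has the form $\rho(c_j)=e^{X_j}Re^{-X_j}$, with $X_j\in\p$ small and $X_1=0$. With $Y_j=\zeta^{j-1}X_j$, the relation reads
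\[
\prod_{j=1}^ne^{Y_j}e^{-\zeta Y_j}=1 .
\]
Expand this by the Baker--Campbell--Hausdorff formula. The first-order terms lie in $\p$. The second-order terms lie in $\kk$, and we project them to its centre. If the claim fails, then rescaling $W_j=(1-\zeta)Y_j$ and passing to a limit gives a non-zero tuple $(W_j)$ with $W_1=0$, $\sum W_j=0$ and
\[
\sum_{i<j}\operatorname{Im}\langle W_i,W_j\rangle-\frac12\cot\frac\pi n\sum_j|W_j|^2=0 .
\]
Write $W_j=\sum_{k=1}^{n-1}\zeta^{jk}w_k$. The left-hand side becomes
\[
\frac n2\sum_{k=1}^{n-1}\Bigl(\cot\frac{\pi k}n-\cot\frac\pi n\Bigr)|w_k|^2 .
\]
Hence $w_k=0$ for $k\geq2$, and $W_1=0$ forces $w_1=0$. This contradiction proves the claim.

Let $U$ be a small compact neighbourhood of $\rho_0$ in $S$. By the claim and compactness, if $\rho\in S$ is close enough to $\rho_0$, then no point of $\partial U$ has the same peripheral eigenvalues as $\rho$. Any deformation of $\rho$ that preserves the peripheral classes can be conjugated so that $\rho(c_1)$ stays fixed, and it then remains in $U$. Every representation close to $\rho_0$ is conjugate to such a $\rho$. By Lemma~\ref{lem:nilpotent}, all Zariski dense representations close to $\rho_0$ are totally non-hyperbolic.

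The group $\pi$ is free of rank at least two, and non-trivial word maps on $G$ are dominant \cite{Borel}. By Baire's theorem, some Zariski dense representation close to $\rho_0$ sends every non-trivial element to a regular semisimple element. This representation is reduced and totally elliptic.
\end{proof}

\section{Totally elliptic representations into $\GL_r\C$}

\subsection{Overview}
We deduce Theorem~\ref{thm:D} from Theorem~\ref{thm:A}. The Zariski closure of the image may be disconnected, so we first pass to a suitable subsurface.

\subsection{Semisimple representations}

\begin{proof}[Proof of Theorem~\ref{thm:D}]
Let $H$ be the real Zariski closure of $\rho(\pi)$. It is reductive. Suppose that it is not compact. Then either the centre of its identity component contains a non-trivial split torus, or its Lie algebra has a non-compact simple ideal.

In the first case, let $A$ be the maximal such torus. The group $H$ permutes the weight spaces of $A$ in $\C^r$. The subgroup $H_0$ that preserves each of them is normal, of index at most $r!$. Let $\varphi$ be the homomorphism on $H_0$ that records $\log|\det|$ on each weight space. Its kernel is algebraic, normal in $H$, and of infinite index. So $\varphi$ is non-trivial on $\rho(\pi)\cap H_0$. For $g$ large in terms of $r$, Lemma~\ref{lem:handles} applied to $H/\ker\varphi$ gives a simple closed curve $\gamma$ with $\rho(\gamma)\in H_0$ and $\varphi(\rho(\gamma))\neq0$. Then $\rho(\gamma)$ is not elliptic, a contradiction.

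In the second case, let $\g$ be the ideal and $G$ its adjoint group. Let $\mathfrak s\cong\g^j$ be the sum of the $H$-conjugates of $\g$. For a given $r$, there are finitely many possibilities for $\mathfrak s$ up to isomorphism. Consider the induced representation $\sigma\colon\pi\to\Aut(\mathfrak s)$ and the normal subgroup $H_0=G^j$, whose index is bounded in terms of $r$.

The group $\sigma(\pi)\cap H_0$ is Zariski dense in $H_0$, and $\sigma(\pi)$ permutes the factors transitively. So the $\sigma(\pi)$-conjugates of any non-trivial element of $\sigma(\pi)\cap H_0$ generate a Zariski dense subgroup of $H_0$. Choose a non-zero polynomial $P$ on $H_0^2$ whose non-vanishing implies that a pair projects to a Zariski dense subgroup of the first factor. Choose an algebraic representation of $\Aut(\mathfrak s)$ in which $P$ extends to a bilinear form on the span $\cA$ of $H_0$.

For $g$ large in terms of $r$, Lemmas~\ref{lem:handles} and~\ref{lem:span} give a row of $N(G)$ blocks $B$ of positive genus such that $\sigma(\pi_B)\subset H_0$ and $\sigma(S_B)$ spans $\cA$. Merge them and project to the first factor. We obtain a Zariski dense totally elliptic representation into $G$ of a once-punctured surface of genus at least $N(G)$. After filling in the puncture if its image is trivial, this representation is reduced. This contradicts Theorem~\ref{thm:A}.
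\end{proof}

\end{document}
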